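\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{satz}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\Sg}{\mathcal S}
\newcommand{\Pt}{\mathcal P}\newcommand{\eps}{\varepsilon}\newcommand{\x}{\mathsf x}
\newcommand{\dd}{\mathsf d}\newcommand{\li}{\operatorname{li}}

\begin{document}
\title{\sc The error term in the growth of conjugacy classes of nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Hadamard manifold and $\Gamma$ a discrete torsion free isometry group with a rank one axis. We compare the number of closed geodesics through a bounded set with $\li(e^{\delta t})$. Under a regularity condition on the metric and a nondegeneracy condition on the limit set, we give necessary and sufficient conditions for a polynomial, stretched exponential or exponential error term. We also find the exact order of the error for a class of groups without a growth gap at infinity.
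\end{abstract}

\section{Introduction}

Let $M$ be a complete smooth Riemannian manifold of nonpositive curvature, $X$ its universal cover, $\Gamma$ the deck group and $\delta$ the critical exponent of $\Gamma$. We ask how well the number of primitive closed geodesics of period $\le t$ is approximated by $\li(e^{\delta t})$, where $\li(x)=\int_2^x du/\log u$.

For compact manifolds of negative curvature the two quantities are asymptotic, by a theorem of G.~A.~Margulis \cite{M}. An exponentially small relative error was obtained for surfaces by M.~Pollicott and R.~Sharp \cite{PS}, using work of D.~Dolgopyat \cite{D}. For arbitrary dimension see L.~Stoyanov \cite{St} and W.~Wu \cite{W}. For compact rank one manifolds, G.~Knieper \cite{K} found the order of growth and R.~Ricks \cite{Ri} the asymptotics.

If $M$ is not compact, one counts the closed geodesics through a bounded set $W$. In negative curvature, B.~Schapira and S.~Tapie \cite{ST}, extending work of T.~Roblin \cite{Ro}, proved Margulis' asymptotics when the Bowen--Margulis measure is finite and mixing. In nonpositive curvature, G.~Link \cite[Theorem~1]{L} showed that the count $P(t;W)$ has exponential growth rate $\delta$, and that for ``weakly cocompact'' groups
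$$ e^{\delta t}/(bt)\le P_h(t;W)\le P(t;W)\le b\,e^{\delta t}.$$
Neither result has an error term. We will show that the error is governed by the long excursions of geodesics out of a compact set.

As in \cite{L}, we assume that the limit set $L_\Gamma$ is infinite and that some element of $\Gamma$ has an axis bounding no flat half plane. A geodesic, or a unit vector tangent to it, has {\sf rank one} if it carries no nonzero perpendicular parallel Jacobi field. A bounded open subset $W$ of the unit tangent bundle $SX$ is {\sf admissible} if it contains a rank one vector with both endpoints in $L_\Gamma$. If $M$ has a rank one closed geodesic, the unit vectors over any sufficiently large bounded open subset of $X$ form an admissible set.

Let $P(t;W)$ be the number of conjugacy classes of primitive axial elements of translation length $l(\gamma)\le t$ which have a representative with an axis through $W$. Let $P_h(t;W)$ count those whose axes bound no flat half plane. Thus our geodesics are oriented; identifying $\gamma$ with $\gamma^{-1}$, as in \cite{L}, halves the main term. Put
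$$E(t;W):=e^{-\delta t}\big(\li(e^{\delta t})-P(t;W)\big).$$

Fix $o\in X$, write $|\gamma|=d(o,\gamma o)$, and choose a closed ball $K\subset X$ whose interior contains the foot points of $W$. Following \cite{PiS,Y}, let $\Gamma_K$ be the set of $\gamma\in\Gamma$ such that some geodesic segment from $K$ to $\gamma K$ misses the interior of every translate of $K$. Put
$$\rho_K(t):=\sum_{\gamma\in\Gamma_K,\ |\gamma|>t}e^{-\delta|\gamma|}.$$
The group $\Gamma$ is {\sf divergent} if $\sum_{\gamma\in\Gamma} e^{-\delta|\gamma|}=\infty$. Weakly cocompact groups are divergent by \cite[Lemma~3.10]{L}. Our hypotheses are the following.
\begin{itemize}
\item[(H1)] The curvature tensor and each of its covariant derivatives are bounded.
\item[(H2)] Suppose a rank one geodesic from $\xi\in L_\Gamma$ to $\eta\in L_\Gamma$ crosses a hypersurface $\Sigma$ transversally, and $U$ is a neighborhood of $\eta$ in $L_\Gamma$. Then the points where the geodesics from $\xi$ to $U$ meet $\Sigma$ do not lie in a $C^1$ hypersurface of $\Sigma$.
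\end{itemize}
Near $\eta$, the crossing point depends continuously and injectively on the endpoint. Hence (H2) holds if no nonempty open subset of $L_\Gamma$ embeds topologically in $\mathbb R^{\dim X-2}$. In particular it holds for all surfaces, and in every dimension if $L_\Gamma=\partial X$.

\begin{satz}
Assume {\rm(H1)} and {\rm(H2)}, and let $W$ be admissible.
\begin{enumerate}
\item[(a)] Let $\beta>1$. Then $E(t;W)=O(t^{-\beta})$ if and only if $\Gamma$ is divergent and $\rho_K(t)=O(t^{-\beta})$.
\item[(b)] Let $0<\alpha\le1$. Every admissible $W'\subseteq W$ satisfies $E(t;W')=O(e^{-ct^\alpha})$ for some $c=c(W')>0$ if and only if $\Gamma$ is divergent and $\rho_K(t)=O(e^{-ct^\alpha})$ for some $c>0$.
\end{enumerate}
\end{satz}

If the excursions grow regularly, we obtain the sign and the exact order of the error. Here $f\asymp g$ means that $f/g$ eventually lies between two positive constants.

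\begin{satz}
In the setting of Theorem~1, suppose that $\Gamma$ is divergent and that $\#\{\gamma\in\Gamma_K:|\gamma|\le t\}\asymp e^{\delta t}t^{-\beta-1}$ with $\beta>1$. Then
$$\li(e^{\delta t})-P(t;W)\asymp e^{\delta t}t^{-\beta}.$$
\end{satz}

Both theorems also hold with $P_h$ in place of $P$. Polynomial tails arise from cusps whose critical exponent equals $\delta$; divergent groups with such cusps were constructed by M.~Peign\'e \cite{Pe}. Our conclusions are much finer than those of \cite{L}, but that paper needs neither (H1), (H2) nor a rank one geodesic. We make no claim without these assumptions.

Several ingredients are adapted from earlier work. The coding is an inducing scheme in the spirit of \cite{Yo}, made exact by a saturation like that in \cite{BBFS}. Lemma~\ref{tails} extends the growth tightness theorem of \cite{Y} to subexponential tails in our setting. The cancellation mechanism is that of \cite{D}. Polynomial approximation is used to find the scales of oscillation for Anosov flows in \cite{TZ,W}, and Sections~3 and~4 are closest to \cite{W}. Truncation of return times comes from \cite{Me}. That the tail gives the second term is known in operator renewal theory \cite{Sa,G}.

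In Section~2 we code closed geodesics by a free semigroup. Section~3 studies how lengths change when words are concatenated, and Section~4 derives from this an estimate for transfer operators. The theorems are proved in Section~5.

\section{A free semigroup of axial isometries}

Throughout, $c$ and $C$ are positive constants which may change from line to line. By \cite[Theorem~2.8]{B} (see \cite[Proposition~2.6]{L}), $L_\Gamma$ is perfect, $\Gamma$ acts minimally on it, and for all $\xi,\eta\in L_\Gamma$ there are $\gamma_n\in\Gamma$ with $\gamma_no\to\xi$ and $\gamma_n^{-1}o\to\eta$. We call the last property {\sf duality}. We have $\delta>0$, and $\delta<\infty$ by (H1).

Boundary points near the ends of a rank one geodesic are joined by nearby rank one geodesics \cite[Lemma~2.2]{L}. As $\Gamma$ is countable, $W$ therefore contains a rank one vector $v$ with endpoints in $L_\Gamma$ which is tangent to no axis. Changing $o$ affects none of our statements, so we let $o$ be the foot point of $v$. With $t_0$ as in the next lemma, put
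\begin{align*}
C^\pm(r)&=\{z\in\overline X: d(o,z)\ge t_0,\ \angle_o(\pm v,z)\le r\},\\
G(r)&=\{g\in\Gamma: go\in C^+(r),\ g^{-1}o\in C^-(r)\}.
\end{align*}
By duality $G(r)\neq\emptyset$. Since $v$ is tangent to no axis, $\min_{G(r)}|g|\to\infty$ as $r\to0$.

\begin{lem}\label{cross}
There are $t_0,r_0>0$ and a closed ball $\Sigma\subset v^\perp$ about $0$, which we identify with $\exp_o\Sigma$, with the following property. Let $r\le r_0$, $p\in C^-(r)\cap X$ and $q\in C^+(r)\cap X$. Then the Hessian of $y\mapsto d(p,y)+d(y,q)$ on $\Sigma$ lies between $c$ and $C$. The minimum point $\x(p,q)$ is interior to $\Sigma$ and lies on $[p,q]$, whose tangent vector there is within $Cr$ of $v$.
\end{lem}
\begin{proof}
For $u\in SX$ and a vector $e$ with the same foot point, let $I_u(e)$ be the minimum of the index form on $[0,t_1]$ along the geodesic of $u$, taken over normal fields with initial value $e^\perp$. This form is continuous in $u$. It bounds from below the Hessian of the distance to any point of that geodesic beyond time $t_1$. As $v$ has rank one, $I_v+I_{-v}$ is positive definite on $v^\perp$ for large $t_1$. Take $t_0=t_1+1$.

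For small $\Sigma$ and $r_0$ the two gradients almost cancel on $\Sigma$, so the lower bound also holds in the coordinates of $\Sigma$. The upper bound follows from (H1). The gradient at $0$ is $O(r)$, hence $|\x(p,q)|\le Cr$, and we decrease $r_0$ to make this point interior. There the incoming and outgoing directions are close to $v$ and have the same component tangent to $\Sigma$, so they agree.
\end{proof}

By uniform convexity and the convergence of normalized distance functions to Busemann functions, $\x$ extends continuously to $C^-(r_0)\times C^+(r_0)$. The point $\x(p,q)$ still lies on a geodesic from $p$ to $q$ which passes within $Cr$ of $v$. For $g\in G(r)$ and $q\in C^+(r)$, the geodesic from $o$ to $gq$ passes within $Cr$ of $gv$. Comparison gives
\begin{equation}\label{ang}
\angle_o(go,gq)\le Cr/|g|,\qquad d(o,gq)\ge|g|+d(o,q)-Cr,
\end{equation}
and likewise for $g^{-1}$ and $C^-(r)$. Conversely, since $\Gamma$ acts freely, for small $r$ we have:
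\begin{equation}\label{conv}
\begin{array}{c}\text{if a geodesic passes within $r$ of $gv$ and later within $r$ of $g'v$,}\\ \text{where $g\ne g'$, then $g^{-1}g'\in G(Cr)$.}\end{array}
\end{equation}

We now fix a small $\eps>0$. For the finitely many multiples $r=C\eps$ used below, we may assume that the angle in (\ref{ang}) is at most $\eps/10$, that the loss of length is at most $1$, and that $|g|\ge10$. We may also assume that all vectors within $C\eps$ of $v$ have rank one and lie in $W$.

Put $\angle^\pm g=\angle_o(\pm v,g^{\pm1}o)$. Call $g,g'\in G(2\eps)$ {\sf right neighbors} if $g^{-1}g'\in G(2\eps)^{\pm1}$, and {\sf left neighbors} if $g'g^{-1}\in G(2\eps)^{\pm1}$. The connected components of these two graphs are the right and left {\sf classes}.

\begin{lem}
The function $\angle^+$ varies by at most $\eps/5$ on each right class, and $\angle^-$ varies by at most $\eps/5$ on each left class.
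\end{lem}
\begin{proof}
Let $g_0,\dots,g_m$, $m\ge1$, be a simple path of right neighbors on which $|g_0|$ is minimal. We claim that $g_0^{-1}g_mo\in C^+(3\eps)$. By minimality and (\ref{ang}) we have $g_0^{-1}g_1\in G(2\eps)$, which settles $m=1$.

In general let $g_p$ be shortest among $g_1,\dots,g_m$. By induction, each of $g_p^{-1}g_1o$ and $g_p^{-1}g_mo$ equals $o$ or lies in $C^+(3\eps)$. So $[o,g_1o]$ passes within $C\eps$ of both $g_0v$ and $g_pv$. By (\ref{conv}) and minimality, $h=g_0^{-1}g_p\in G(C\eps)$. By (\ref{ang}), both $g_0^{-1}g_1o$ and $g_0^{-1}g_mo$ are seen from $o$ within angle $\eps/10$ of $ho$. This proves the claim.

Now join two elements of a right class by a simple path. The claim and (\ref{ang}) show that on both of them $\angle^+$ is within $\eps/10$ of its value on the shortest element of the path. Left classes are symmetric.
\end{proof}

Let $\Sg$ consist of those $g\in G(2\eps)$ whose right class contains an element with $\angle^+\le\eps$ and whose left class contains an element with $\angle^-\le\eps$. Then $G(\eps)\subset\Sg\subset G(6\eps/5)$. For $g,g'\in\Sg$, the product $gg'$ lies in $G(2\eps)$, is a right neighbor of $g$ and is a left neighbor of $g'$. So $\Sg$ is a semigroup, and $|gg'|\ge|g|+|g'|-1$.

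It is generated by the set $\A$ of its indecomposable elements, the {\sf letters}. We write $\#w$ for the number of letters of a word $w$. For a neighborhood $O$ of $v$, let $\B(O)$ be the set of $\gamma$ such that some segment from $K$ to $\gamma K$ has no tangent vector in $\Gamma O$.

\begin{prp}\label{code}
\begin{enumerate}
\item[(1)] $\Sg$ is free on $\A$. Each word $w$ has a rank one axis through $W$, and $|w|-1\le l(w)\le|w|$. A word which is not a proper power of a word is primitive in $\Gamma$. Words conjugate in $\Gamma$ are cyclic permutations of each other.
\item[(2)] For small $O$, the set $\B=\B(O)$ contains $\A$. It also contains every element with an axis through $W$ which is not conjugate to a word.
\item[(3)] There are a finite set $F$ and an integer $m$ such that $\Gamma=F\Sg F$ and the following holds. If some segment from $K$ to $\gamma K$ does not pass within $C\eps$ of $\Gamma v$, then $\gamma\in FwF$ with $\#w\le m$.
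\item[(4)] There is an admissible $W'\subset W$ such that at most one letter has a conjugate with an axis through $W'$.
\end{enumerate}
\end{prp}
\begin{proof}
A {\sf marking} is a sequence $(\gamma_i)_{i\in\mathbb Z}$ with all $\gamma_i^{-1}\gamma_{i+1}\in\Sg$. By (\ref{ang}), $\gamma_io$ converges as $i\to\pm\infty$. By Lemma~\ref{cross} the limits are joined by a rank one geodesic, which is therefore unique, and it passes within $C\eps$ of every $\gamma_iv$.

The union of two markings of one geodesic, ordered along it, is again a marking. Indeed, let $x$ precede $y$ in the union, so that $x^{-1}y\in G(C\eps)$ by (\ref{conv}). Choose $z$ after $y$ from the same marking as $x$. Then $\angle^+(x^{-1}y)\le\angle^+(x^{-1}z)+\eps/10\le2\eps$, and similarly for $\angle^-$. Hence all these quotients lie in $G(2\eps)$. It follows that $x^{-1}y$ is a right neighbor of $x^{-1}z\in\Sg$. In the same way it is a left neighbor of an element of $\Sg$, so it lies in $\Sg$.

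Thus a marked geodesic has a largest marking, and this is its only marking whose increments are letters. The axis of $w$ is marked by $(w^i)$, and $\Gamma$ maps largest markings to largest markings. Applying this to two factorizations of $w$, to a root of $w$, and to a conjugating element proves (1).

(2) Let $O\subset W$ be small and open. If an axis of $\gamma$ meets $gO$, then $g^{-1}\gamma g\in G(\eps)$ by (\ref{conv}). So $\gamma$ is conjugate to a word, and $g$ belongs to the largest marking of the axis. This gives the second statement.

Suppose that $a\in\A$ and that $[o,ao]$ has a tangent vector in $gO$ with $g\ne\mathrm{id},a$. Then $\angle^-g\le\eps$ and $\angle^+(g^{-1}a)\le\eps$. Both elements lie in $G(2\eps)$ by (\ref{conv}) and (\ref{ang}). They are a right and a left neighbor of $a$ respectively, so both lie in $\Sg$, a contradiction. Removing short pieces from the ends of $[o,ao]$ now shows that $a\in\B$.

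(3) Suppose $\gamma_no\to\xi\in L_\Gamma$ and $\gamma_n^{-1}o\to\eta$. By minimality there are $f,f'\in\Gamma$ with $f\xi$ interior to $C^+(\eps)$ and $f'^{-1}\eta$ interior to $C^-(\eps)$. Then $f\gamma_nf'\in G(\eps)$ for large $n$. Compactness now gives $F$. If $\gamma=fw_1w_2f'$ with $f,f'\in F$ and both words long, every segment from $K$ to $\gamma K$ has its ends in $fw_1C^\mp(2\eps)$. It therefore passes within $C\eps$ of $fw_1v$.

(4) Choose $g\in G(r)$ with $r$ so small that the axis of $g$ meets $O$. Let $W'$ consist of the vectors of $O$ whose geodesic later meets $gO$. If a conjugate of a letter $a$ has an axis through $W'$, its largest marking contains $\mathrm{id}$ and $g$. So $g$ is a power of $a$.
\end{proof}

For $\mathcal X\subset\Gamma$ let $\nu_{\mathcal X}$ be the measure on $\mathbb R$ with mass $e^{-\delta|\gamma|}$ at $|\gamma|$ for each $\gamma\in\mathcal X$. Put $\rho_{\mathcal X}(t)=\nu_{\mathcal X}(t,\infty)$. For $\beta>0$ and $0<\alpha\le1$ we consider the conditions
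\begin{gather*}
(T_\beta)\ \ \rho_{\mathcal X}(t)=O(t^{-\beta}),\qquad (L_\beta)\ \ \nu_{\mathcal X}[t,t+1]=O(t^{-\beta-1}),\\
(S_\alpha)\ \ \rho_{\mathcal X}(t)=O(e^{-ct^\alpha})\ \text{ for some }c>0.
\end{gather*}

\begin{lem}\label{tails}
We have $\sum_{\#w=n}e^{-\delta|w|}\le1$ for all $n$, the measure $\nu_\B$ is finite, and $\rho_K(t)\le C\rho_\A(t/m-C)$. Each of the three conditions passes from $\Gamma_K$ to $\B$. In particular, each of $(T_\beta)$ and $(S_\alpha)$ holds for all of $\Gamma_K,\A,\B$ or for none.
\end{lem}
\begin{proof}
For $s>\delta$, freeness gives $\sum_j(\sum_{\#w=n}e^{-s|w|})^j\le\sum_\Gamma e^{-s|\gamma|}<\infty$. This proves the first statement. Proposition~\ref{code}(3) gives the bound on $\rho_K$. The same two facts, applied to the semigroup built with a much smaller $\eps$, show that $\nu_\B$ is finite.

Let $\gamma\in\B$, and take a segment as in the definition of $\B$. Starting from its initial point, repeatedly move on by length $1$ and then to the next point of $\Gamma K$, stopping at the end. This factors $\gamma$ into elements of $F_1\Gamma_K\cup F_1$, for a fixed finite set $F_1$. Group the factors in blocks of $q$, so that $\gamma=g_1\cdots g_jg'$ with $g'$ an incomplete block. With $C_K=2\operatorname{diam}K$ we have
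$$0\le |g_1|+\dots+|g_j|+|g'|-|\gamma|\le C_K(j+1).$$

Complete blocks lie in $\B$ and have length at least $q-1-C_K$. So for large $q$, the measure $\nu$ of the set of all complete blocks has mass at most $e^{-\delta C_K}/2$. The three conditions are stable under convolution and under bounded displacement of atoms. They therefore pass from $\Gamma_K$ to $\nu$ and to the measure $\nu'$ of incomplete blocks. Finally,
$$\nu_\B[t,t+1]\le\sum_{j\ge0}e^{\delta C_K(j+1)}(\nu^{*j}*\nu')[t,\,t+1+C_K(j+1)].$$
For $(T_\beta)$ and $(L_\beta)$, one of the $j+1$ summands is at least $t/(j+1)$. This costs a power of $j$, which the factor $2^{-j}$ absorbs. For $(S_\alpha)$, integrate the submultiplicative function $e^{cx^\alpha}$, with $c$ so small that $e^{\delta C_K}\int e^{cx^\alpha}d\nu<1$.
\end{proof}

\section{Mixed derivatives of the distance}

For $g\in\Sg$ and $x,y\in\Sigma$ put $S_g(x,y)=d(x,gy)$ and $H_g=\partial_x\partial_yS_g$. Let $\|\cdot\|_k$ be the maximum of the derivatives of order $\le k$ on $\Sigma^2$. Up to uniformly invertible factors, $H_g$ is the inverse of the Jacobi tensor $Y$ with $Y(0)=0$, $Y'(0)=\mathrm{id}$, evaluated at the end of $[x,gy]$. By Rauch comparison its singular values lie in $[e^{-C|g|},C/|g|]$.

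By (H1), the time one map of the geodesic flow has bounded derivatives in normal charts. So the derivatives of $(x,u)\mapsto(x,\exp_xu)$ grow at most exponentially in $|u|$. The same holds for its inverse, because $d\exp_x$ does not contract. Hence
\begin{equation}\label{Ck}
\|S_g\|_{k+2}\le e^{C_k|g|}.
\end{equation}

By Lemma~\ref{cross}, $S_{gg'}(x,z)=\min_y(S_g(x,y)+S_{g'}(y,z))$. Let $Q$ be the Hessian at the minimum point $y$. Implicit differentiation gives $\partial_xy=-Q^{-1}H_g^T$, $\partial_zy=-Q^{-1}H_{g'}$ and
\begin{equation}\label{coc}
H_{gg'}=H_g\,\partial_zy=(\partial_xy)^TH_{g'}=-H_gQ^{-1}H_{g'}.
\end{equation}
We take $\eps$ so small that $|H_g|$ and $|Q^{-1}||H_g|$ are always at most $1/8$. With the convention $|H_{\mathrm{id}}|=1$ we obtain:
\begin{equation}\label{step}
\begin{array}{c}\text{adding a letter $a$ at either end of $w$ multiplies $|H_w|$,}\\ \text{along a given geodesic, by a factor in }[e^{-C_0|a|},1/2].\end{array}
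\end{equation}

Let $\Omega^+$ and $\Omega^-$ be the spaces of words $\eta=a_1a_2\cdots$ and $\xi=\cdots a_{-1}a_0$. In the arguments of $\x$, such words stand for their endpoints $\lim a_1\cdots a_no$ and $\lim a_0^{-1}\cdots a_{-n}^{-1}o$. For finite words, $\x(u,z)$ means $\x(u^{-1}o,zo)$. The formulas for $\partial_xy$ and $\partial_zy$ show:
\begin{equation}\label{hol}
\begin{array}{c}\text{the $n$ letters on each side of the junction}\\ \text{determine $\x(\xi,\eta)$ up to $C2^{-n}$.}\end{array}
\end{equation}

Put $F_w(x,y)=S_w(x,y)-S_w(x,0)-S_w(0,y)+|w|$. Then $\|F_w\|_1\le C\|H_w\|_0$ and $\|F_w\|_k\le C\|H_w\|_k$. The length $|uwz|$ is the minimum of
$$[S_u(0,x)+S_w(x,0)]+[S_w(0,y)+S_z(y,0)]-|w|+F_w(x,y).$$
Both brackets are uniformly convex, so
\begin{equation}\label{len}
|uwz|=|uw|+|wz|-|w|+F_w\big(\x(u,w),\x(w,z)\big)+O(\|H_w\|_0^2).
\end{equation}

Fix $k\ge3$ and $T>0$, and put $\varkappa=(\log2)/C_k$. A word $a_1\cdots a_n$ is {\sf tame} if $|a_l|\le T+\varkappa\min(l,n-l)$ for all $l$. Let $\mathrm{jet}(w)$ be the supremum of the derivatives of $H_w$ of order $<k$ at the points $(\x(\xi,w),\x(w,\eta))$ with $\xi\in\Omega^-$, $\eta\in\Omega^+$.

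\begin{lem}\label{taylor}
There is $C_T=C(k,T)$ such that $\|H_w\|_k\le C_T$ for tame $w$. If $w$ and $uwz$ are tame and $1\le r=\#u=\#z\le\#w$, then
$$\|H_{uwz}\|_k\le C_T\big(2^{-kr}\|H_w\|_k+\mathrm{jet}(w)\big).$$
\end{lem}
\begin{proof}
For a tame word $a_1\cdots a_n$, let $a_1\cdots a_lx_l$ be the point where $[x_0,a_1\cdots a_nx_n]$ crosses $a_1\cdots a_l\Sigma$. Put $e_l=\min(l,n-l)$. We claim that, as functions of $(x_0,x_n)$,
$$|D^px_l|\le C_T2^{-e_l}\qquad(1\le p\le k+1).$$
Differentiate the equation $\partial_yS_{a_l}(x_{l-1},x_l)+\partial_xS_{a_{l+1}}(x_l,x_{l+1})=0$ a total of $p$ times. This gives
$$|D^px_l|\le\tfrac18\big(|D^px_{l-1}|+|D^px_{l+1}|\big)+|R_l|.$$
Each term of $R_l$ contains one derivative of $S_{a_l}$ or $S_{a_{l+1}}$ and at least two lower derivatives of $x_{l-1},x_l,x_{l+1}$. By (\ref{Ck}), tameness and induction on $p$, we have $|R_l|\le C_T2^{e_l}4^{-e_l}$. So $Y=\max_l2^{e_l}|D^px_l|$ satisfies $Y\le Y/2+C_T$. This proves the claim, and with (\ref{coc}) the first assertion.

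The word $wz$ is also tame. Using (\ref{coc}) twice, write $H_{uwz}=A\,(H_w\circ\Psi)\,A'$, where $\Psi=(x_r,x_{r+\#w})$. By the claim, $\|A\|_k,\|A'\|_k\le C_T$, and the derivatives of $\Psi$ of orders $1,\dots,k$ are at most $C_T2^{-r}$.

Let $\xi$ end with $u$ and let $\eta$ begin with $z$. By (\ref{hol}), the image of $\Psi$ lies within $C_T2^{-r}$ of $(\x(\xi,w),\x(w,\eta))$. Expand $H_w$ to order $k-1$ at this point. The Taylor polynomial contributes at most $C_T\,\mathrm{jet}(w)$. On the image of $\Psi$, the $p$-th derivative of the remainder is at most $C_T2^{-(k-p)r}\|H_w\|_k$. In the chain rule it is multiplied by $p$ derivatives of $\Psi$, which gives the other term.
\end{proof}

Given $\theta>0$, call $w$ {\sf regular} if it is tame and $\mathrm{jet}(w)\ge\theta\|H_w\|_k$. The next lemma is the only place where (H2) enters.

\begin{lem}\label{ample}
There are $c>0$, $n_0$ and finite sets $\Xi^\pm\subset\Omega^\pm$ such that every regular $w$ with $\#w\ge n_0$ has the following properties.
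\begin{enumerate}
\item[(1)] $|H_w(x,y)|\ge c\|H_w\|_k$ for some $x\in\x(\Xi^-,w)$ and $y\in\x(w,\Xi^+)$.
\item[(2)] For some $x,x'\in\x(\Xi^-,w)$ and $y,y'\in\x(w,\Xi^+)$,
$$|F_w(x,y)-F_w(x,y')-F_w(x',y)+F_w(x',y')|\ge c\|H_w\|_k.$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Lambda^\pm\subset L_\Gamma$ be the closure of the set of endpoints of $\Omega^\pm$. By duality and (\ref{ang}), $\Lambda^+$ contains $U=\{\zeta\in L_\Gamma:\angle_o(v,\zeta)<\eps\}$. Every neighborhood of the endpoint of a word $\eta$ contains $gU$ for a long prefix $g$ of $\eta$. So every nonempty open subset of $\Lambda^+$ contains a nonempty open subset of $L_\Gamma$, and likewise for $\Lambda^-$. Choose sequences of words whose endpoints are dense in $\Lambda^\pm$.

Suppose that $w_n$ violates the lemma for $c=1/n$, $n_0=n$ and the first $n$ words of these sequences. Along a subsequence, $w_no\to q$ and $w_n^{-1}o\to p$. After division by $\|H_{w_n}\|_k$, we may also assume that $F_{w_n}\to F$ and $H_{w_n}\to H=\partial_x\partial_yF$ in $C^{k-1}$. Put $Y_1=\x(\Lambda^-,q)$ and $Y_2=\x(p,\Lambda^+)$. By regularity, some derivative of $H$ of order $<k$ is nonzero at a point of $Y_1\times Y_2$.

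By (H2) and the implicit function theorem, a $C^1$ function which is constant on $Y_i$ has zero differential on $Y_i$. Applying this repeatedly shows that $H$ does not vanish identically on $Y_1\times Y_2$. If all mixed differences of $F$ vanished there, then $\partial_xF(x,\cdot)$ would be constant on $Y_2$ for each $x\in Y_1$, and $H$ would vanish. By density, (1) and (2) thus hold for all large $n$ with fixed words and a fixed $c$. This is a contradiction.
\end{proof}

From now on, regular words are required to have at least $n_0$ letters.

\section{Transfer operators}

Let $\sigma$ be the shift on $\Omega^+$. Put $\tau(a_1a_2\cdots)=\lim_n(|a_1\cdots a_n|-|a_2\cdots a_n|)$, which is a Busemann cocycle, and let $\tau_n$ be its Birkhoff sums. For $\#u=n$ we have $|u|-1\le\tau_n(u\eta)\le|u|$ and $\tau_n(u^\infty)=l(u)$.

Put $\dd(\eta,\eta')=\|H_w\|_0\le2^{-\#w}$, where $w$ is the longest common prefix of $\eta$ and $\eta'$. By (\ref{step}) and (\ref{len}),
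\begin{equation}\label{dist}
\dd(u\eta,u\eta')\le2^{-n}\dd(\eta,\eta'),\qquad|\tau_n(u\eta)-\tau_n(u\eta')|\le C\dd(\eta,\eta').
\end{equation}

Assume that $\Gamma$ is divergent. We use the Ruelle--Perron--Frobenius theorem for summable H\"older potentials on a countable full shift \cite{MU,AD}. Let $\mathcal H$ be the space of bounded functions that are Lipschitz for the metric $2^{-\#w}$. On $\mathcal H$, the operator $\mathcal Lf(\eta)=\sum_ae^{-\delta\tau(a\eta)}f(a\eta)$ has a simple leading eigenvalue and a spectral gap. This eigenvalue is $1$, by Lemma~\ref{tails}, divergence and $\Gamma=F\Sg F$.

The eigenfunction $h=\lim\mathcal L^n1$ is bounded away from $0$ and $\infty$, and is $\dd$-Lipschitz by (\ref{dist}). Put $\Pt f=\mathcal L(hf)/h$ and write $\Pt^nf(\eta)=\sum_{\#u=n}p(u,\eta)f(u\eta)$. There is a mixing invariant probability $\mu$ with
$$\|\Pt^nf-\mu(f)\|_{\mathcal H}\le Ce^{-cn}\|f\|_{\mathcal H},\qquad p(u,\eta)\asymp\mu[u]\asymp e^{-\delta|u|}.$$
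We extend $\mu$ to two-sided sequences $(a_l)$. Given all letters on one side of a position, the adjacent block equals $u$ with probability $\asymp e^{-\delta|u|}$.

For the rest of this section assume $\sum_a|a|e^{-\delta|a|}<\infty$. Fix $\alpha\in[0,1]$; if $\alpha>0$, assume also that $\A$ satisfies $(S_\alpha)$. A sequence of events is {\sf likely} if the probability of failure tends to $0$ and is $O(e^{-cn^\alpha})$.

\begin{lem}\label{prob}
\begin{enumerate}
\item[(1)] For each $\iota>0$ there is $T$ such that $\sum_{l=1}^n|a_l|1_{|a_l|>T}\le\iota n$ is likely.
\item[(2)] For each finite set $\mathcal U$ of words there is $c>0$ with the following property. Suppose that at some positions $j\ge j_0$ a word of $\mathcal U$ is predicted to follow, by a rule depending only on $(a_l)_{l\le j}$. Given $(a_l)_{l\le j_0}$, the probability that there are at least $q$ predictions and fewer than $cq$ correct ones is at most $e^{-cq}$. The same holds from right to left.
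\end{enumerate}
\end{lem}
\begin{proof}
(1) For $\alpha=0$ use the ergodic theorem. For $\alpha>0$, a letter longer than $n$ occurs with probability $O(ne^{-cn^\alpha})$. Let $s=c'n^{\alpha-1}$ with $c'$ small. Given the past, the expectation of $\exp(s|a_l|1_{T<|a_l|\le n})$ is at most
$$1+Cs\sum_{|a|>T}|a|e^{c'|a|^\alpha-\delta|a|}\le1+s\iota/2$$
for large $T$. Now apply Markov's inequality.

(2) Successively keep only predictions which do not overlap the last one kept. A fixed proportion remains, and each is correct with conditional probability bounded below. Apply Chernoff's bound.
\end{proof}

Write $w_{ij}=a_{i+1}\cdots a_j$ for the {\sf window} with ends $i$ and $j$. Given $B>1$, call a word $w$ {\sf good} if it is regular and $1\le B\|H_w\|_0\le B\|H_w\|_k\le C_*$.

\begin{prp}\label{good}
One can choose $k,T,\theta,C_*,D_0$, independent of $B$, such that the following is likely, uniformly for large $B$ and $n\ge4\log_2B$. For all but $n/20$ of the indices $1\le i\le n/2$, there is a good window $w_{i'j'}$ with $i\le i'<i+D_0$ and $j'\le n$.
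\end{prp}
\begin{proof}
Let $J_{ij}$ be the value of $|H_{w_{ij}}|$ along the geodesic coded by $(a_l)$.

{\sl Step 1: windows at the right level.} For $1\le i\le n/2$ let $j\ge i$ be maximal with $BJ_{ij}\ge1$. By (\ref{step}), $j\le3n/4$ and $BJ_{ij}<e^{C_0|a_{j+1}|}$, so each $j$ comes from at most $C|a_{j+1}|$ values of $i$. Discard the pairs $(i,j)$ with $|a_{j+1}|>T_0$. For large $T_0$ it is likely, by Lemma~\ref{prob}(1), that there are at most $n/40$ of them.

Each index is an end of boundedly many remaining pairs. Choose $\iota>0$ such that deleting $4\iota n$ indices destroys at most $n/40$ pairs. We will delete four sets of indices, each likely to have at most $\iota n$ elements. For a remaining pair put $m=j-i$ and $w_r=w_{i+r,j-r}$.

{\sl Step 2: control of long letters.} Delete the indices lying in an interval of $[1,n]$ on which the average of $C_0|a_l|$ exceeds $\Lambda$. For large $\Lambda$ there are few enough of them, by Lemma~\ref{prob}(1) and the maximal inequality. Now (\ref{step}) gives
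\begin{equation}\label{J}
B\le Ce^{\Lambda m},\qquad 1\le BJ_{i+r,j-r}\le Ce^{2\Lambda r}.
\end{equation}
In particular $m\to\infty$ with $B$. Fix $k$ with $(k-2)\log2>28\Lambda$.

Call an index $p$ {\sf calm} if $|a_l|\le T+\varkappa|l-p|$ for $1\le l\le n$. Windows with calm ends are tame. At most $\sum_l(2|a_l|/\varkappa+1)1_{|a_l|>T}$ indices are not calm. So for large $T$ we may likewise delete the indices lying in an interval in which more than a tenth are not calm. Then for every $D\le m/3$, at least four fifths of $w_0,\dots,w_D$ are tame.

Call $D\le m/3$ {\sf low} if $w_D$ is tame and $B\|H_{w_D}\|_k\le e^{7\Lambda D}$. By (\ref{J}) and Lemma~\ref{taylor}, some $D\in[m/6,m/3]$ is low when $B$ is large.

{\sl Step 3: many regular windows.} Choose $n_1$ with $2C_T\le2^{n_1}$, and put $\theta=2^{-kn_1}$. Let $D$ be low and large. Pick $D=r_0>\dots>r_q\ge0$ with gaps at least $n_1$, with $q\ge D/(2n_1)$, and with all $w_{r_s}$ tame.

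By Lemma~\ref{taylor}, passing from $w_{r_s}$ to $w_{r_{s+1}}$ multiplies $\|H\|_k$ by at most $2^{n_1}$. If $w_{r_s}$ is not regular, the factor is at most $2^{(1-k)n_1}$. If fewer than $q/2$ of these words were regular, we would get
$$1\le B\|H_{w_{r_q}}\|_k\le2^{-(k-2)D/4}e^{7\Lambda D}<1.$$
So at least $D/(4n_1)$ of $w_0,\dots,w_D$ are regular.

{\sl Step 4: matching both ends.} Use Lemma~\ref{ample}(1) and (\ref{hol}), enlarging $n_0$ if necessary. We obtain $n_2$, and for each regular $w$ two words $u(w),z(w)$ of $n_2$ letters from a fixed finite set, with this property: if the window $w$ is preceded by $u(w)$ and followed by $z(w)$, then its value of $J$ is at least $c\|H_w\|_k$.

Call a triple of integers $(i,j,D)$ a {\sf candidate} if $D\ge D_0$, $i+D<j-D$ and $1\le B\|H_{w_{i+D,j-D}}\|_0\le e^{7\Lambda D}$. For a candidate consider the regular windows among the $w_r$ with $n_2\le r<D$.
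\begin{itemize}
\item Delete $j$ if there are at least $D/(5n_1)$ of them, but fewer than $c_1D$ are followed by $z(w_r)$.
\item Delete $i$ if at least $c_1D$ of them are followed by $z(w_r)$, but none of these is preceded by $u(w_r)$.
\end{itemize}

For fixed $j$ and $D$ there are $O(D)$ candidates by (\ref{step}), and they are determined by the letters up to $j-D$. The event that one of them causes the deletion of $j$ depends only on the letters up to $j$. By Lemma~\ref{prob}(2), for small $c_1$ and large $D_0$, its probability given the letters up to $j-D$ is at most $e^{-2c_2D}$. Here $c_2>0$ does not depend on $D_0$.

If $\iota n$ indices $j\in[1,n]$ are deleted in this way, a greedy choice from the right gives disjoint intervals $(j-D,j]$, of total length at least $\iota n$, for which these events occur. Summing over all such families bounds the probability by
$$e^{-c_2\iota n}\Big(1+\sum_{D\ge D_0}e^{-c_2D}\Big)^n\le e^{-c_2\iota n/2}$$
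for large $D_0$. The second rule is treated in the same way, reading from right to left.

{\sl Step 5: descent.} Let $(i,j)$ be a remaining pair and let $D\ge D_0$ be low. Then $(i,j,D)$ is a candidate. By Steps 3 and 4 and (\ref{J}), there is $r<D$ such that $w_r$ is regular and $B\|H_{w_r}\|_k\le Ce^{2\Lambda r}$, with $C$ independent of $D_0$. If $r\ge D_0$ and $D_0$ is large, then $r$ is low and we repeat. We finally reach $r<D_0$, and $w_r$ is good with $C_*=Ce^{2\Lambda D_0}$.
\end{proof}

Assign to each letter an arbitrary new length $|a|^*$. Put $\tau^*(a\eta)=\tau(a\eta)-|a|+|a|^*$ and $\Pt_zf=\Pt(e^{-z\tau^*}f)$. For $|b|\ge1$ let $\|f\|_{(b)}=\max(\|f\|_\infty,\mathrm{Lip}_\dd(f)/|b|)$.

\begin{prp}\label{dolg}
There are constants, independent of the new lengths, such that for all real $b$ with $|b|\ge b_1$ and all $n$,
$$\|\Pt_{ib}^n\|_{(b)}\le C|b|\exp\big(-cn(\log|b|)^{\alpha-1}\big).$$
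\end{prp}
\begin{proof}
By (\ref{dist}), with $C$ independent of $L$,
\begin{multline}\label{LY}
|\Pt_{ib}^Lf(\eta)-\Pt_{ib}^Lf(\eta')|\\
\le C\sum_{\#u=L}p(u,\eta)\big(|b|\dd(\eta,\eta')|f(u\eta)|+|f(u\eta)-f(u\eta')|\big).
\end{multline}
In particular, the powers of $\Pt_{ib}$ are uniformly bounded.

Let $L=2n_3$ with $n_3\ge2D_0$ large, and let $0<\epsilon_0<1/2$ be small depending on $n_3$. Let $\|f\|_{(b)}\le1$ and $f_s=\Pt_{ib}^{sL}f$. Define $G_0=1$ and $G_s=\chi_s\Pt^LG_{s-1}$. Here $\chi_s=1-\epsilon_0$ where $|f_s|^2\le(1-\epsilon_0)\Pt^LG_{s-1}$, and $\chi_s=1$ elsewhere. Induction, using (\ref{LY}) and the Cauchy--Schwarz inequality, gives
\begin{equation}\label{cone}
|f_s|^2\le G_s,\qquad|f_s(\eta)-f_s(\eta')|\le C_1|b|\dd(\eta,\eta')\sqrt{G_s(\eta)},
\end{equation}
with $C_1=4C$, provided $2^L\ge C_1$.

Take $B=C'|b|$ with $C'$ a large constant, and let $w$ be good. For large $|b|$, tameness and (\ref{step}) force $\#w>n_3$. Split $w=w'w''$ with $\#w'\le n_3$. Consider the four infinite words in Lemma~\ref{ample}(2). Let $u_1,u_2$ be the last $L-\#w'$ letters of the left ones, and $z_1,z_2$ the first $n_3$ letters of the right ones. For $\eta_1\in[w''z_1]$ and $\eta_2\in[w''z_2]$ put
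$$\Delta=\sum_{p,q=1}^2(-1)^{p+q}\,\tau_L^*(u_pw'\eta_q).$$
The new lengths cancel in $\Delta$. By (\ref{len}) and (\ref{hol}), $\Delta$ differs from the mixed difference in Lemma~\ref{ample}(2) by $O(2^{-n_3}\|H_w\|_0+\|H_w\|_0^2)$. So for large $n_3$ and $|b|$ we have $c_3\le|b\Delta|\le1$, with $c_3>0$ independent of $n_3$.

We claim that for each $s$, $\chi_s=1-\epsilon_0$ on all of $[w''z_1]$ or on all of $[w''z_2]$. Otherwise choose $\eta_1,\eta_2$ with $\chi_s(\eta_q)=1$. For $\eta=\eta_q$ and $Z_u=e^{-ib\tau_L^*(u\eta)}f_{s-1}(u\eta)$ we then have
\begin{align*}
\epsilon_0\Pt^LG_{s-1}(\eta)&>\Pt^LG_{s-1}(\eta)-|f_s(\eta)|^2\\
&=\sum_up(u,\eta)\big(G_{s-1}(u\eta)-|Z_u|^2+|Z_u-f_s(\eta)|^2\big).
\end{align*}
By tameness, the two branches $u=u_pw'$ have weight at least some $p_0(n_3)>0$. For them it follows that $Z_u/f_s(\eta)=1+O(\sqrt{\epsilon_0/p_0})$ and $G_{s-1}(u\eta)\le4|Z_u|^2$. Now (\ref{cone}) gives $f_{s-1}(u\eta_2)/f_{s-1}(u\eta_1)=1+O(2^{-n_3})$. Hence $e^{-ib\Delta}=1+O(2^{-n_3}+\sqrt{\epsilon_0/p_0})$. This contradicts the bounds on $|b\Delta|$ and proves the claim.

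Let $n$ be a multiple of $L$. By (\ref{step}), boundedly many good windows share an end. So by Proposition~\ref{good} it is likely that at least $cn$ positions $j\le n$ end a good window whose left end lies in some $[sL-n_3,sL]$, $s\ge1$. At each such $j$, take the shortest such window, split it at $sL$, and predict the word $z_q$ given by the claim.

A correct prediction gives $\chi_s\circ\sigma^{sL}=1-\epsilon_0$, and each $s$ arises from boundedly many $j$. By Lemma~\ref{prob}(2),
$$\int|\Pt_{ib}^nf|^2d\mu\le\int G_{n/L}\,d\mu=\int\prod_{s\le n/L}\chi_s\circ\sigma^{sL}\,d\mu\le\epsilon_n,$$
where $\epsilon_n\to0$ and $\epsilon_n=O(e^{-cn^\alpha})$.

Apply the spectral gap of $\Pt$ to $|\Pt_{ib}^nf|$, and then use (\ref{LY}). We get
$$\|\Pt_{ib}^{3n}f\|_{(b)}\le C\big(\sqrt{\epsilon_n}+|b|e^{-cn}\big).$$
If $n$ is about a large multiple of $\log|b|$, this is at most $\exp(-c(\log|b|)^\alpha)$ for large $|b|$. Iteration proves the proposition.
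\end{proof}

\section{Growth of conjugacy classes}

Until further notice, $\Gamma$ is divergent and $\A$ satisfies either $(T_\beta)$ with $\beta>1$ or $(S_\alpha)$. In the first case put $\alpha=0$ and $\varphi(x)=c_0\log x$. In the second case put $\varphi(x)=c_0x^\alpha$. For small $c_0>0$,
\begin{equation}\label{mom}
\sum_a|a|e^{\varphi(|a|)-\delta|a|}<\infty.
\end{equation}

Given a large $R$, call a letter {\sf long} if $|a|>R$. A {\sf truncation} is a choice of $|a|^*\in[R/2,R]$ for each long letter, with $|a|^*=|a|$ for the others. With $\kappa=\varphi(R)/R$ we then have $\kappa|a|^*\le\varphi(|a|)$. For a word $w=a_1\cdots a_n$, let $|w|^*$ and $l^*(w)$ be $|w|$ and $l(w)$ minus $\sum_i(|a_i|-|a_i|^*)$. Cylinders with $|w|^*$ in a unit interval are disjoint, so
\begin{equation}\label{ren}
\sum_{x\le|w|^*\le x+1}e^{-\delta|w|}\le C.
\end{equation}
This also holds without truncation.

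Let $\Pi^*$ be the measure with mass $e^{-\delta l(w)}/\#w$ at $l^*(w)$ for each nonempty word $w$. Put
$$\pi^*(t)=\int_{[0,t]}e^{-\delta(t-x)}d\Pi^*(x),$$
and let $\pi(t)$ be the same quantity without truncation. Let $P_c(t)$ count the primitive conjugacy classes of words with $l(w)\le t$. By Proposition~\ref{code}(1),
$$\pi(t)=e^{-\delta t}\sum_{m\ge1}P_c(t/m)/m=e^{-\delta t}P_c(t)+O(te^{-\delta t/2}).$$

\begin{prp}\label{trunc}
There is $c>0$ such that for every $A\ge1$, all sufficiently large $R$, and uniformly in the truncation and in $R\le t\le AR$,
$$\pi^*(t)=e^{-\delta t}\li(e^{\delta t})+O(t^2e^{-c\kappa t}).$$
\end{prp}
\begin{proof}
The Laplace transform of $\Pi^*$ is $\Phi(z)=\sum_nZ_n(z)/n$, where
$$Z_n(z)=\sum_{\#w=n}e^{-\delta l(w)-zl^*(w)}=\sum_{\#w=n}(\Pt_z^n1_{[w]})(w^\infty).$$
We may assume that $\kappa$ is small, decreasing $c_0$ if $\alpha=1$. For $-\kappa\le\Re z\le1$, (\ref{mom}) gives $\Pt|e^{-z\tau^*}|\le1+C\kappa$. Hence $|Z_n(z)|$ and $\sum_{\#w=n}\|\Pt_z^n1_{[w]}\|$ are at most $Ce^{C\kappa n}$. Here the norm is $\|\cdot\|_{\mathcal H}$ for bounded $b=\Im z$, and $\|\cdot\|_{(b)}$ for large $|b|$.

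We use Ruelle's telescoping argument (see \cite{PS}). For a bounded operator $\mathcal Q$ and $0\le m\le n$, let $T_m(\mathcal Q)=\sum_{\#w=m}(\mathcal Q\Pt_z^n1_{[w]})(w^\infty)$, where for $m=0$ we evaluate at any fixed point. Passing from $m-1$ to $m$ moves each evaluation point by at most $2^{1-m}$. Therefore
\begin{equation}\label{ruelle}
|T_n(\mathcal Q)|\le C(1+|b|)\sum_{m=0}^n(2/3)^m\|\mathcal Q\Pt_z^{n-m}\|.
\end{equation}

{\sl Small $z$.} Let $|z|\le b_0$ with $b_0$ small, and $\Re z\ge-\kappa$. By (\ref{mom}), $\|\Pt_z-\Pt\|\le C|z|$. So $\Pt_z$ has a simple leading eigenvalue $\lambda(z)=\mu(e^{-z\tau^*})+O(|z|^2)$ and a uniform spectral gap. Let $\mathcal Q=h_z\otimes\nu_z$ be the spectral projection. Then $T_n(1-\mathcal Q)=O(e^{-cn})$ by (\ref{ruelle}). With $h_{z,n}=\sum_{\#w=n}h_z(w^\infty)1_{[w]}$ we have
$$T_n(\mathcal Q)=\lambda^n+\nu_z\big(\Pt_z^n(h_{z,n}-h_z)\big)=\lambda^n+O((2/3)^n).$$
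Consequently
\begin{equation}\label{Zn}
Z_n(z)=\lambda(z)^n+O(e^{-cn}).
\end{equation}
By (\ref{mom}) and dominated convergence, $(1-\lambda(z))/z$ is uniformly close to $\mu(\tau^*)\asymp1$. So $\Phi(z)+\log z$ extends to a uniformly bounded holomorphic function on this region.

{\sl The rest of the imaginary axis.} Without truncation, $\Pt_{ib}$ depends continuously on $b$. It has spectral radius less than $1$ on $\mathcal H$ unless $e^{-ib\tau}$ is H\"older cohomologous to a constant \cite{AD}. For $b\ne0$ the latter would give $|Z_n(imb)|=Z_n(0)\asymp1$ for all integers $m$, contradicting Proposition~\ref{dolg} and (\ref{ruelle}).

For bounded $b$, truncation changes $\Pt_{ib}$ by $O(\rho_\A(R))$. So $Z_n(ib)=O(e^{-cn})$ uniformly for $b_0/4\le|b|\le b_1$ and large $R$. For $b_1\le|b|\le e^{\kappa t}$ and large $R$ we have $(\log|b|)^{\alpha-1}\ge\kappa$. Altogether
$$|Z_n(ib)|\le C(1+|b|)^2e^{-c\kappa n}\qquad(b_0/4\le|b|\le e^{\kappa t}).$$
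Apply the two constants theorem on half discs of radius $\kappa$. This bound then persists, with smaller $c$, for $|\Re z|\le2c'\kappa$ and $b_0/2\le|b|\le e^{\kappa t}-1$, where $0<c'<1$ is a constant.

{\sl Inversion.} Put $\omega=e^{-c'\kappa t/20}$. On the rectangle $|\Re z|\le c'\kappa$, $|\Im z|\le\omega^{-3}$, the function $-\Phi'$ has a single pole, at $0$, with residue $1$. By Cauchy's estimate it is $O(t^2\omega^{-6})$ on the boundary. By (\ref{ren}) it is $O(t^2)$ on the line $\Re z=1/t$.

Approximate $x^{-1}e^{-\delta(t-x)}1_{[t/2,t]}(x)$ from above and below by smooth functions $\psi$ supported in $[t/2-1,t+1]$, with $L^1$ error $O(\omega)$ and $\|\psi'''\|_{L^1}=O(\omega^{-2})$. With $\hat\psi(z)=\int\psi(x)e^{zx}dx$,
$$\int x\psi(x)\,d\Pi^*(x)=-\frac1{2\pi i}\int_{\Re z=1/t}\hat\psi(z)\Phi'(z)\,dz.$$
Move the part $|\Im z|\le\omega^{-3}$ to $\Re z=-c'\kappa$. The residue is $\int\psi$. On the new vertical segment $\hat\psi=O(\omega^{10})$, and on the other pieces $\hat\psi=O(\omega^{-2}|z|^{-3})$. So the total error is $O(t^2\omega)$. The range $x<t/2$ contributes $O(e^{-\delta t/2})$ to both sides of the assertion.
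\end{proof}

We next undo the truncation. For a long letter $a$ put
$$U_a(x)=e^{-\delta x}\#\{w:\ l(aw)\le|a|+x\},$$
where $w$ runs over the possibly empty words without long letters. Then $U_a\le C$ by (\ref{ren}), and $U_a(x)=0$ for $x<-1$. Rotate every word containing a long letter so that it starts with one. This gives
\begin{equation}\label{one}
\pi^*(t)=\pi_0(t)+\sum_{|a|>R}e^{-\delta|a|}U_a(t-|a|^*)+O\big(t\rho_\A(R)^2\big).
\end{equation}
Here $\pi_0$ comes from the words without long letters. The error accounts for the words $aw_1a'w_2$ with $a,a'$ long: by (\ref{ren}), summation over $w_2$ gives a factor $O(1)$ and summation over $w_1$ a factor $O(t)$. Formula (\ref{one}) also holds for $\pi$, with $|a|^*=|a|$.

Put $E_c(t)=e^{-\delta t}(\li(e^{\delta t})-P_c(t))$.

\begin{lem}\label{Ec}
Under $(S_\alpha)$ we have $E_c(t)=O(e^{-ct^\alpha})$. Under $(T_\beta)$ with $\beta>1$ we have $E_c(t)=O(t^{-\beta})$. In the latter case there are $c,C>0$ such that for every $0<\iota<1/4$,
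$$E_c(t)\ge c\,\rho_\A(t+1)-C\big(\rho_\A((1-\iota)t)-\rho_\A(t+1)\big)-O_\iota(t^{1-2\beta}).$$
\end{lem}
\begin{proof}
Under $(S_\alpha)$ take $R=t$ in Proposition~\ref{trunc} and (\ref{one}).

Under $(T_\beta)$ take $R=\iota't$, with $\iota'<\iota$ so small that the error in Proposition~\ref{trunc} is $O(t^{1-2\beta})$ at all times $t'\in[\iota t,2t]$. The main term there does not depend on the truncation, and the numbers $|a|^*$ can be chosen independently of each other. Comparing (\ref{one}) for two truncations therefore gives
$$\sum_{|a|>R}e^{-\delta|a|}\operatorname*{osc}_{[t'-R,\,t'-R/2]}U_a=O(t^{1-2\beta}).$$
Boundedly many such intervals cover $[\iota t,t]$, so the same bound holds for the oscillation on $[\iota t,t]$. Now compare $\pi$ with the truncation $|a|^*=R$. We find
$$E_c(t)=\sum_{|a|>(1-\iota)t}e^{-\delta|a|}\big(U_a(t-R)-U_a(t-|a|)\big)+O(t^{1-2\beta}).$$
It remains to show that $U_a(t-R)\ge c$ for large $t$, with $c$ independent of $a$ and $\iota$.

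Every infinite word has a longest prefix $w$ with $|w|\le x$. Hence $1\le C\sum_{|w|\le x}e^{-\delta|w|}\rho_\A(x-|w|)$. By (\ref{ren}) and the integrability of $\rho_\A$, the terms with $x-|w|$ larger than a constant contribute at most $1/2$. So at least $ce^{\delta x}$ words have $|w|\le x$. By (\ref{ren}), at most $Cx\rho_\A(R)e^{\delta x}$ of them contain a long letter. For $x=t-R$ this is $o(e^{\delta x})$. Since $l(aw)\le|a|+|w|$, we are done.
\end{proof}

We now drop the assumptions made at the beginning of this section. By Proposition~\ref{code}, for both $P$ and $P_h$,
\begin{equation}\label{non}
0\le E_c(t)-E(t;W)\le n_\B(t):=e^{-\delta t}\#\{\gamma\in\B:|\gamma|\le t+C\}.
\end{equation}
Both $n_\B(t)$ and $\int_{t/2}^tn_\B$ are $O(\rho_\B(t/4)+e^{-\delta t/4})$.

\begin{proof}[Proof of Theorem 1]
The ``if'' parts follow from Lemmas~\ref{tails} and~\ref{Ec} and from (\ref{non}). Conversely, either error bound gives $\int e^{-\delta t}dP(t;W)=\infty$. Each class counted has a representative with $|\gamma|\le l(\gamma)+C$, so $\Gamma$ is divergent.

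In case (b), take $W'$ from Proposition~\ref{code}(4). Then
$$\#\{a\in\A:|a|\le t\}\le P(t;W)-P(t;W')+1=O(e^{\delta t-ct^\alpha}).$$
So $\A$, and hence $\Gamma_K$, satisfies $(S_\alpha)$.

In case (a) put $\beta_0=\min(\beta,3/2)$. We first show that $\A$ satisfies $(T_{\beta_0})$. Integration by parts gives, as $s\downarrow0$,
$$\Psi(s):=\int e^{-(\delta+s)t}dP(t;W)=-\log s+\mathrm{const}+O(s^{\beta_0-1}).$$
Work without truncation, and put $q(s)=\mu(1-e^{-s\tau})$. Then $\|\Pt_s-\Pt\|_{\mathcal H}\le Cq(s)\to0$. So the proof of (\ref{Zn}) applies for small $s\ge0$, and $1-\lambda(s)=q(s)+O(q(s)^2)$.

The function $\Psi(s)+\log(1-\lambda(s))$ consists of three parts: the sum $\sum_n(Z_n-\lambda^n)/n$, a correction for proper powers, and the classes not represented by words. All three are bounded, the last because $\nu_\B$ is finite. Hence $q(s)\asymp s$, and $\mu(\tau)<\infty$ by Fatou's lemma.

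It follows that $Z_n(s)-Z_n(0)$ and $1-\lambda(s)^n$ are $O(ns)$, and that $\B$ satisfies $(T_1)$. So each of the three parts is a constant plus $O(s\log(1/s))$. We conclude that $q(s)/s=\mu(\tau)+O(s^{\beta_0-1})$. Since $\mu(\tau)-q(s)/s\ge s^{-1}\mu\{\tau\ge2/s\}$, this gives $(T_{\beta_0})$.

Now suppose that $(T_{\beta_0})$ holds for some $1<\beta_0<\beta$, and let $\beta_1=\min(\beta,2\beta_0-1,\beta_0+1)$. Average the lower bound of Lemma~\ref{Ec} over $t\in[(1-\iota)x,x-1]$, and use (\ref{non}). We obtain
$$\rho_\A(x)\le\frac{C}{C+c}\,\rho_\A((1-2\iota)x)+O_\iota(x^{-\beta_1}).$$
Choose $\iota$ with $\frac C{C+c}(1-2\iota)^{-\beta_1}<1$. Iteration shows that $x^{\beta_1}\rho_\A(x)$ is bounded. After finitely many such steps we reach $(T_\beta)$, and Lemma~\ref{tails} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 2]
The hypothesis gives $(L_\beta)$ for $\Gamma_K$, and $\rho_K(t)\asymp t^{-\beta}$. The upper bound thus follows from Theorem~1(a). By Lemma~\ref{tails}, $\A$ and $\B$ satisfy $(L_\beta)$, and $\rho_\A(t)\ge ct^{-\beta}$. Hence $n_\B(t)=O(t^{-\beta-1})$, and $\rho_\A((1-\iota)t)-\rho_\A(t+1)\le C\iota t^{-\beta}$ for large $t$. For small $\iota$, Lemma~\ref{Ec} and (\ref{non}) now give $E(t;W)\ge ct^{-\beta}$ for large $t$.
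\end{proof}

We remark that for a compact rank one manifold, $W$ and $K$ can be chosen so large that every closed geodesic is counted and $\Gamma_K$ is empty. Theorem~1(b) then applies with $\alpha=1$.

\end{document}
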